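\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\ff}{\mathsf f}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}

\title[Sheaves on the plane and the M5-brane index]{Non-Stationary Ruijsenaars Functions, Sheaves on the Projective Plane, and the M5-Brane Index}
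\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, in every rank $N$, the generating series for the equivariant $\chi_y$-genera of the stacks of semistable sheaves on $\PP^2$ with $c_1=0$, twisted by the determinant line bundle. This series is a geometric form of the superconformal index of $N$ M5-branes. We prove that it equals the instanton sum recently proposed for that index by Bullimore--Mouland and by Okazaki. The conjectured symmetry of that sum in the instanton parameter and the two equivariant parameters follows. More generally, the Nekrasov function with adjoint matter and arbitrary Coulomb parameters is obtained from parabolic sheaves on $\PP^2$. Wall-crossing on the blown-up plane expresses the series through four non-stationary Ruijsenaars functions, and these are glued in pairs by a Gaussian identity.
\end{abstract}
\maketitle

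\section{Introduction}
Shiraishi's non-stationary Ruijsenaars function $f^{\widehat{\mathfrak{gl}}_N}(x,p|s,\kappa|q,t)$ \cite{S} generates the $\chi_y$-genera of the affine Laumon spaces. Here we use it as a local building block for sheaves on a compact surface. The outcome is an identity between a series attached to $\PP^2$ and a single Nekrasov function (Theorems \ref{main} and \ref{parabolic}). The three torus weights of $\PP^2$ become the instanton parameter and the two equivariant parameters of the Nekrasov function.

Fix $N\geq 2$. For a monomial $w\neq1$, put
\[
[w]=\frac{t^{1/2}-t^{-1/2}w}{1-w},\qquad \Bigl[\sum n_ww\Bigr]=\prod[w]^{n_w},\qquad \Bigl(\sum n_ww\Bigr)^*=\sum n_ww^{-1}.
\]

\begin{dfn}
For an $N$-tuple $\boldsymbol\lambda$ of partitions, put $W=\sum_ax_a$ and $V=\sum_a\sum_{(i,j)\in\lambda^{(a)}}x_aq_2^{j-1}q_3^{i-1}$. The Nekrasov function with adjoint matter is
\[
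Z(x)=\sum_{\boldsymbol\lambda}q_1^{|\boldsymbol\lambda|}\bigl[WV^*+q_2q_3W^*V-(1-q_2)(1-q_3)VV^*\bigr].
\]
\end{dfn}
This is the series of $\chi_y$-genera of the moduli spaces of framed sheaves. We expand it in $q_1,q_2,q_3$. The coefficients are Laurent polynomials in $x$ and $t$.

Let $(\CC^*)^3$ act on $\PP^2$ so that $H^0(\cO(1))$ has character $q_1+q_2+q_3$. Let $\fM_n$ be the stack of slope semistable torsion free sheaves $\cE$ on $\PP^2$ of rank $N$, with $c_1=0$ and $c_2=n$. It carries the determinant line bundle
\begin{equation}\label{mu}
\mu=\det R\Gamma(\cE(-2))\otimes\det R\Gamma(\cE(-1))^{-1}.
\end{equation}
For a smooth projective variety $X$ with an equivariant line bundle $\mu$, consider the character
\[
I(X)=\sum_j(-1)^jt^{\dim X-j}\chi(X,\Omega_X^j\otimes\mu).
\]
In \S\ref{genera} we extend $I$ additively to stacks, with the usual rule $I(X/GL_r)=I(X)/\prod_{i=0}^{r-1}(t^r-t^i)$.

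\begin{dfn}
Set
$\displaystyle\cI_N=(-1)^Nt^{N(N-1)/2}\sum_{n\geq0}t^{-Nn}I(\fM_n)$.
\end{dfn}
The $n$-th term is homogeneous of degree $n$ in $q_1,q_2,q_3$. Our main result is the following.

\begin{thm}\label{main}
We have
\begin{equation}\label{main-eq}
\cI_N=\Exp\left(\frac{(1-t^N)(t-q_2q_3)}{(1-t)(1-q_2)(1-q_3)}\right)Z(t^{N-1},\dots,t,1).
\end{equation}
\end{thm}

The left-hand side is symmetric in $q_1,q_2,q_3$ by construction, and the right-hand side has explicit denominators. This gives a new property of each.

\begin{cor}\label{triality}
The right-hand side of \eqref{main-eq} is symmetric in $q_1,q_2,q_3$. The series $(t;t)_N\cI_N$ has coefficients in $\ZZ[t^{\pm1}]$.
\end{cor}
For instance, in terms of Schur polynomials in $q_1,q_2,q_3$,
\[
(t;t)_2\,\cI_2=1+(t+t^2)s_1+(t+2t^2+t^3+t^4)s_2+(t^3-t-1)s_{11}+\cdots.
\]

We explain the origin of \eqref{main-eq}. Kim, Kim, Kim and Lee \cite{KKKL} proposed to compute the superconformal index of the six-dimensional $(2,0)$ theory on $N$ M5-branes by reduction along the Hopf fibres of $S^5$. This gives a gauge theory on $\PP^2\times\mathbb R$ with a Chern--Simons term, whose geometric counterpart is $\mu$. They checked agreement with supergravity on $AdS_7\times S^4$ at low instanton numbers. Recently Bullimore and Mouland \cite{BM}, and Okazaki \cite{O}, conjectured that the index is the instanton sum on the right of \eqref{main-eq}. Okazaki also proposed a sum over fluxes on $\PP^2$. The hidden symmetry of the instanton sum was tested in \cite{BM} for $N\leq4$. Theorem \ref{main} identifies the instanton sum with the count on $\PP^2$, for all $N$ and to all orders. The large $N$ limit of the instanton sum is proved in \cite{BM} to be the supergravity index. Hence we also obtain:

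\begin{cor}
Let $e_i$ be the elementary symmetric polynomials in $q_1,q_2,q_3$, and let $t'=e_3/t$. Coefficientwise in the $q_i$ and $t$,
\[
\lim_{N\to\infty}\cI_N=\Exp\left(\frac{(t+t')(1-e_3)-e_2+e_1e_3}{(1-t)(1-t')(1-q_1)(1-q_2)(1-q_3)}\right).
\]
\end{cor}

Two limits of these statements should be noted. The identification of $\cI_N$ with a path integral is physics: we take the semistable stack as the definition, and do not compare it with the contour prescription of \cite{KKKL}. Also, we do not treat the further expected symmetry $t\leftrightarrow t'$.

Theorem \ref{main} is deduced from a formula with free Coulomb parameters. Let $\ell$ be the coordinate line whose equation has weight $q_1$. Let $\fP_{n,d}$ be the stack of sheaves $\cE\in\fM_n$ with a chain $\cE(-\ell)=\cE_0\subset\cE_1\subset\dots\subset\cE_N=\cE$ such that $\cE_i/\cE_0$ has rank $i$ and degree $-d_i$ on $\ell$. Put
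\[
G(x)=\sum_{n,d}t^{-Nn}I(\fP_{n,d})\prod_{i=1}^{N-1}\Bigl(\frac{x_{i+1}}{tx_i}\Bigr)^{d_i},\qquad
\phi=\frac{t-q_2q_3}{(1-q_2)(1-q_3)}-t .
\]

\begin{thm}\label{parabolic}
We have
\[
G(x)=\frac{t^{-N(N-1)/2}(t-1)^{-N}}{\prod_{i<j}(1-tx_j/x_i)(1-x_j/tx_i)}\,
\Exp\Bigl(\phi\sum_{i,j=1}^Nx_i/x_j\Bigr)\,Z(x).
\]
\end{thm}

The passage from $\PP^2$ to an empty chamber on its blow-up follows Yoshioka \cite{Y} and G\"ottsche--Nakajima--Yoshioka \cite{GNY}. The use of non-abelian localization for wall-crossing follows \cite{TW,HL,KM}. The gluing formula (Theorem \ref{gluing}) is an affine Cherednik--Macdonald--Mehta identity, and its proof adapts arguments of Chalykh and Chalykh--Etingof \cite{C,CE}. Related identities were conjectured in \cite{LNS,Sh}.

The plan is as follows. Section \ref{genera} defines $I$ for stacks and describes the effect of local modifications of sheaves. Section \ref{glue} proves the gluing formula. Section \ref{wall} carries out the wall-crossing, and Section \ref{proofs} completes the proofs.

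We write $(u;q)_n=\prod_{i=0}^{n-1}(1-q^iu)$. The plethystic exponential $\Exp$ is taken in all the variables, so that $\Exp(w)=1/(1-w)$ for a monomial $w$, and $\Log$ is its inverse. The sign $\doteq$ means equality up to a nonzero factor in $\QQ(t^{1/2})$.

\section{Twisted $\chi_y$-genera of moduli stacks}\label{genera}

\subsection{The functional $I$}
Let a torus $\mathbb T$ act on a quasi-projective variety $B$. The Grothendieck dual of the motivic Chern class \cite{BSY,FRW} assigns to each equivariant morphism $f:X\to B$ a class $h(X)\in K_0^{\mathbb T}(B)[t]$. It is additive in $X$, and compatible with products and proper direct images. It satisfies $h(X\times\mathbb A^1)=t\,h(X)$, and
$h(X)=\sum_j(-1)^jt^{\dim X-j}Rf_*\Omega_X^j$ if $X$ is smooth and $f$ is proper. We set $I(X)=\chi(B,h(X)\otimes\mu)$. Here either $B$ is projective and $\mu$ is an equivariant line bundle, or $B$ is an affine cone contracted by $\mathbb T$ and $\mu$ is trivial.

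\begin{lem}\label{forget}
A linear relation among $\mathbb T$-varieties over $B$ which holds in the non-equivariant group $K_0(\mathrm{Var}/B)$ is respected by $I$.
\end{lem}
\begin{proof}
Let $\mathcal U=(\CC^m\setminus0)^{\dim\mathbb T}$. The quotient $\mathcal U/\mathbb T$ is paved by cells over which $\mathcal U$ is trivial. So the class of $(X\times\mathcal U)/\mathbb T$ over $(B\times\mathcal U)/\mathbb T$ depends only on the non-equivariant class of $X$ over $B$. Its image under $h$ is the class induced by $h(X)$, multiplied by $h(\mathcal U/\mathbb T)$, which is invertible over $\QQ(t)$. As $m\to\infty$, this determines the Taylor series of $I(X)$ at $1\in\mathbb T$. For a cone, apply the argument to the direct image in an ambient representation.
\end{proof}

The Grothendieck group of stacks over $B$ with affine stabilizers is obtained from $K_0(\mathrm{Var}/B)$ by inverting the classes $[GL_r]$. Thus $I$ is defined for quotient stacks, and identities for $I$ may be checked without regard to $\mathbb T$.

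\subsection{Kronecker modules}
Let $o_i\in\PP^2$ be the fixed point at which $\cO(1)$ has weight $q_i$, so that $o_2,o_3\in\ell$. Let $S$ be the blow-up at $o_1$, with exceptional curve $E$, hyperplane class $H$ and fibre class $\ff=H-E$. Formula \eqref{mu} defines $\mu$ for sheaves on $S$ too. Call a torsion free sheaf on $\PP^2$ or $S$ \emph{$H$-semistable} if $c_1\cdot H=0$ and no subsheaf has $c_1\cdot H>0$.

For such $\cE$, the sheaves $\cE(-2H)$ and $\cE(-H)$ have only $H^1$. Hence
\[
H^1(\cE(-2H))\otimes H^0(\cO(H))\longrightarrow H^1(\cE(-H))
\]
is a Kronecker module of some dimension $(n,n)$.

\begin{lem}
This Kronecker module is semistable.
\end{lem}
\begin{proof}
The restriction of $\cE\oplus\cO$ to a general plane curve of high degree is semistable \cite{MR}. By \cite{F}, the curve carries a nonzero bundle $\mathcal G$ such that $\mathcal G$ and $\mathcal G\otimes\cE$ are acyclic. The first property gives a resolution $0\to\cO(-2H)^r\to\cO(-H)^r\to\mathcal G\to0$. The second says that the corresponding determinantal semi-invariant is nonzero.
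\end{proof}

We take as our base the projective moduli space $B_n$ of these modules. The bundle $\mu$ descends to $B_n$, and is multiplicative under the direct sum maps $B_n\times B_m\to B_{n+m}$. We have $(B_1,\mu)=(\PP^2,\cO(1))$. Extensions of $H$-semistable sheaves go to sums. A modification of a sheaf at a point adds copies of that point.

\subsection{Local modifications}
A \emph{parabolic structure} along a curve $C$ is a chain $\cE(-C)=\cE_0\subset\dots\subset\cE_N=\cE$ whose quotients $\gr_i$ have rank at most one on $C$. We write $\gr_i$ for $C=\ell$ and $\gr'_i$ for $C=E$. The \emph{series} of a stack $\bigsqcup\mathfrak X_\gamma$ of parabolic sheaves, graded by the numerical class $\gamma$, is
\[
\sum_\gamma t^{-\dim\mathfrak X_\gamma/2}\,I(\mathfrak X_\gamma)\prod_ix_i^{\deg\gr_i}(x'_i)^{\deg\gr'_i},
\]
where $\dim$ is the expected dimension. Since $\dim\fP_{n,d}=2Nn+2\sum d_i+\text{const}$, the series of $\bigsqcup\fP_{n,d}$ is $\doteq G$.

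Let $G^S$ be the series of the $H$-semistable sheaves on $S$ of rank $N$ with $c_1=0$, with parabolic structures along $\ell$ and $E$. Let $Z^S$ be the series of the rank $N$ sheaves on $S$ with $c_1=0$ which are framed along $\ell$ and parabolic along $E$. In $Z^S$, the framing has weights $x_a$, the coordinates of $\PP^2\setminus\ell$ have weights $q_2,q_3$, the variable $q_1$ counts $c_2$, and $\mu$ is trivial. These framed moduli spaces are smooth, and proper over the framed Uhlenbeck spaces (cf.\ \cite{NY}).

\begin{prp}\label{blowup}
There is a nonzero series $U(x',q_1)$ such that $G^S\doteq UG$ and $Z^S\doteq UZ$.
\end{prp}
\begin{proof}
A sheaf on $S\setminus E=\PP^2\setminus o_1$ which is locally free near $o_1$ extends uniquely to a sheaf $\cE^\circ$ on $\PP^2$ which is locally free at $o_1$. Its extensions to $S$ with a parabolic structure along $E$ depend only on the germ of $\cE^\circ$ at $o_1$. This germ is trivial, over any field of definition. So the extensions of a given numerical type form a piecewise trivial fibration, with the same fibre in the compact and in the framed problem. The change of expected dimension depends only on the type. If $c_2$ increases by $n$, then $n$ copies of $o_1$ are added in the base, which contributes $q_1^n$ in both problems. The same holds for torsion free extensions to $\PP^2$. By Lemma \ref{forget}, we may take for $U$ the ratio of the two series of fibres.
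\end{proof}

Let $\fM_n^\circ\subset\fM_n$ consist of the sheaves which are locally free along $\ell$. Let $G^\circ$ be the part of $G$ which comes from these sheaves and from flags of subbundles of $\cE|_\ell$.

\begin{prp}\label{hull}
We have
\begin{align*}
\sum_nt^{-Nn}I(\fM_n)&=\Exp\bigl((t^{-1}+\dots+t^{-N})\phi\bigr)\sum_nt^{-Nn}I(\fM_n^\circ),\\
G&=\Exp\Bigl((1+t^{-1})\sum_{i<j}x_j/x_i+t^{-1}\phi\sum_{i,j}x_i/x_j\Bigr)G^\circ .
\end{align*}
\end{prp}
\begin{proof}
Replace $\cE$, respectively every $\cE_i$, by its double dual near $\ell$. The fibre of this operation parametrizes finite length quotients supported on $\ell$. Bundles and flags are Zariski locally trivial. So the class of the fibre over the symmetric powers of $\ell$ is obtained from the punctual class by the power structure \cite{GLM,R}. With our normalization, and with $p$ counting $c_2$, the punctual series are
\[
\Exp\Bigl((t^{-1}+\dots+t^{-N})\frac p{1-p}\Bigr),\qquad
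\Exp\Bigl(t^{-1}\sum_{i=1}^N\sum_{j>i}x_j/x_i\Bigr)\quad(x_{j+N}=px_j).
\]
These count the Bia\l ynicki-Birula cells in the central fibres of the framed moduli spaces and of the affine Laumon spaces \cite{Y,FGK}. (The second is \eqref{P} below with $q=0$ and $t\to1/t$.) The forms on $\mathrm{Sym}^k\ell$ are the invariant forms on $\ell^k$. So applying $I$ replaces $p^n$ inside $\Exp$ by $t\chi(\cO_\ell(n))-\chi(\Omega_\ell(n))$. This equals $1+t$ for $n=0$, and its sum over $n\geq1$ is $\phi$.
\end{proof}

\section{A gluing formula for $f^{\widehat{\mathfrak{gl}}_N}$}\label{glue}

\subsection{Statement}
A sequence $x=(x_i)_{i\in\ZZ}$ has \emph{nome} $p$ if $x_{i+N}=px_i$. Write $x^{\alpha_i}=x_{i+1}/x_i$, let $Q_+=\sum_{i\in\ZZ/N}\ZZ_{\geq0}\alpha_i$, and let $s_i$ exchange the entries $i$ and $i+1$ periodically. Let $z$ have nome $\kappa$.

A \emph{pattern} is an array $d=(d_{rj})_{r\geq j}$ with $d_{r+N,j+N}=d_{rj}$, whose columns $(d_{jj},d_{j+1,j},\dots)$ are partitions. Put $d_r=\sum_jd_{rj}$ and $V_r=\sum_{j\leq r}z_j^{-1}(1-q^{d_{rj}})/(1-q)$. The cotangent character of the affine Laumon space at $d$ is \cite{FFNR}
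\[
T(d)=\sum_{r=1}^N\bigl(z_r^{-1}V_r^*+qz_{r+1}V_r-(1-q)(V_r-V_{r-1})V_r^*\bigr).
\]
In terms of the rows $Y_r=\sum_{j\leq r}z_jq^{-d_{rj}}$, with geometric series in $\kappa$ summed,
\begin{equation}\label{rows}
T(d)=\frac q{1-q}\sum_{r=1}^N\Bigl((Y_r-Y_{r-1})^*Y_r-\sum_{j\leq r}z_j/z_r\Bigr).
\end{equation}

\begin{dfn}
Set $F(x|z)=\sum_d[T(d)]\prod_{r=1}^Nx^{d_r\alpha_r}$.
\end{dfn}
This is $f^{\widehat{\mathfrak{gl}}_N}(x,p|s,\kappa|q,t)$, with the variables $px_{i+1}/x_i$ and $\kappa s_{i+1}/s_i$ of \cite{S} renamed $x^{\alpha_i}$ and $z^{\alpha_i}$. When all $z^{\alpha_i}\to0$, it becomes \cite[Proposition 1.3]{S}
\begin{equation}\label{P}
P(x)=\Exp\Bigl(\frac{t-q}{1-q}\sum_{i=1}^N\sum_{j>i}x_j/x_i\Bigr).
\end{equation}

Now let $x,x',z$ have nomes $p$, $p'$ and $\kappa=p'/p$. Fix small generic rational numbers $w_1>\dots>w_N>0$ and $w'_1>\dots>w'_N>0$. Define heights by $\hgt p=\hgt p'=1$, $\hgt x_i=-w_i$ and $\hgt x'_i=-w'_i$ for $1\leq i\leq N$. We work with series in $x_i/x_j$, $x'_i/x'_j$ and $p$, over $\QQ(q,\kappa)[t^{\pm1/2}]$, which have finitely many terms below any given height.

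Let $\Omega$ be the set of bijections $\omega:\ZZ\to\ZZ$ with $\omega(i+N)=\omega(i)-N$ and $\sum_{i=1}^N(\omega(i)-i)=0$. It contains $\omega_0(i)=N+1-i$. Write $z\omega=(z_{\omega(i)})_i$. Let $\Inv\omega$ be the finite set of pairs $j<i$ with $\omega^{-1}(j)<\omega^{-1}(i)$, modulo simultaneous shift by $N$. Put
\[
\pi(\zeta)=\Exp\Bigl(\frac{(1-t)(1-q/t)}{1-q}\zeta\Bigr),\quad
\Pi_\omega(z)=\prod_{\Inv\omega}\pi(z_j/z_i),\quad
X_j=\frac1{x_jx'_{\omega^{-1}(j)}} .
\]
The sequence $X$ has nome $\kappa$, and $\hgt(X_j/X_i)>0$ on $\Inv\omega$. Given a function of $z$, expand it in those $z_a/z_b$ ($1\leq a,b\leq N$) for which $\hgt(X_a/X_b)>0$. Then apply
\[
\langle z^\beta\rangle_\omega=q^{-(\beta,\beta)/2}X^\beta\qquad\bigl(\beta\in\ZZ^N,\ \textstyle\sum\beta_a=0\bigr).
\]

\begin{thm}\label{gluing}
For every $\omega\in\Omega$,
\[
\bigl\langle\Pi_\omega(z)F(x|z)F(x'|z\omega)\bigr\rangle_\omega=P(x)\,\Pi_\omega(x^{-1})\,F(x'|x^{-1}\omega).
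\]
\end{thm}

\subsection{The case $t=q^{k+1}$}
Let $k\geq1$ and $t=q^{k+1}$. Only patterns with $d_{rj}-d_{r+1,j}\leq k$ contribute to $F$. So $F$ is a polynomial in any one $x^{\alpha_i}$ when the other degrees are fixed, and each power of $p$ occurs in finitely many terms. Put
\[
D(\zeta)=(q\zeta;q)_k,\qquad \rho(\zeta)=\zeta^kD(1/\zeta)/D(\zeta)=\rho(0)\pi(\zeta).
\]

\begin{prp}\label{BA}
For $i\in\ZZ/N$ and $|j|\leq k$, the following hold.
\begin{enumerate}
\item[(a)] $F(x|z)=x^{k\alpha_i}\rho(z^{\alpha_i})F(s_ix|s_iz)$.
\item[(b)] $F(s_ix|z)=q^{-jk}z^{j\alpha_i}F(x|z)$ when $x^{\alpha_i}=q^j$.
\item[(c)] $\widetilde F=D(z^{\alpha_i})F$ has no poles at $z^{\alpha_i}\in q^\ZZ$, and $\widetilde F(x|s_iz)=q^{-jk}x^{j\alpha_i}\widetilde F(x|z)$ when $z^{\alpha_i}=q^j$.
\end{enumerate}
\end{prp}

\begin{proof}
Define $F_n$ by the same formulas, using finite patterns with $1\leq j\leq r\leq n$ and $d_{nj}=0$. It is the Macdonald function $f^{\mathfrak{gl}_n}(x|z|q,q/t)$ \cite[\S4]{S}. Here it equals the Baker--Akhiezer function divided by its leading term. For $F_n$, properties (a)--(c) are the Weyl invariance of that function and its quasi-invariance in the two sets of variables \cite{C}, \cite[\S3]{CE}. We reduce to this case.

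\emph{Properties (a) and (b).} Fix all rows $r\not\equiv i$. By \eqref{rows}, the sum over row $i$ is proportional to the sum $K$ over row $n-1$ in $F_n$, for large $n$, with rows $n$ and $n-2$ equal to the truncations of $Y_{i+1}$ and $Y_{i-1}$. In $F_n$, different choices of row $n-2$ give linearly independent functions of $x_1,\dots,x_{n-2}$, since their leading monomials differ. Hence $K$ itself satisfies (a) and (b), with $\zeta=z^{\alpha_i}$ replaced by $\eta=\zeta q^{d_{i+1,i}-d_{i+1,i+1}}$.

The factor of proportionality is $x_i^{-d_{i+1,i}}x_{i+1}^{-d_{i+1,i+1}}[R]$, times a monomial in the other variables, where the character $R$ depends only on the fixed rows. The displayed monomial converts $\eta^j$ into $\zeta^j$, which proves (b).

For (a), apply $s_i$ to $x$ and $z$, and exchange columns $i$ and $i+1$ periodically in the fixed rows. The sums $Y_r$ and the monomials do not change. So $R$ changes only through the subtracted sums in \eqref{rows}, for $F$ and for $F_n$. The old value of $R$ minus the new one is
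\[
\frac q{1-q}\bigl((\zeta-\zeta^{-1})-(\eta-\eta^{-1})\bigr).
\]
Its bracket is $\rho(\zeta)/\rho(\eta)$, because $[q\zeta+\zeta^{-1}]=\pi(\zeta)/\pi(q\zeta)$. This proves (a).

\emph{Property (c).} Take $i=1$. Call $g(u_1,u_2)$ \emph{admissible} if $(u_2/u_1)^{-k/2}D(u_2/u_1)g$ is regular at $u_2/u_1\in q^\ZZ$, and unchanged by $u_1\leftrightarrow u_2$ at $u_2/u_1=q^j$ for $|j|\leq k$. Put $e(x,u)=x_1^{\log_qu_1}x_2^{\log_qu_2}$. We know that $\psi(x,u)=e(x,u)F_2(x|u)$ is admissible for all $x$. We must show that $e(x,z)F(x|z)$ is admissible in $(z_1,z_2)$.

Fix the columns $3,\dots,N$, and the sums $d_{r1}+d_{r2}$ for $r\geq2$. Put $y_1=z_1q^{-d_{11}}$, and $y_r=(z_1q^{-d_{r1}},z_2q^{-d_{r2}})$ for $r\geq2$. Split \eqref{rows} into the terms involving only the columns $j=1,2$ (not their translates), and the rest.

The first part contributes the term of $F_2(x|y_2)$ belonging to $y_1$, times a product $\prod_{r\geq2}L(y_{r+1},y_r)$. Up to a power of $t$, the kernel $L$ is the one which passes from row $3$ to row $2$ in $F_3$ at $z_3=0$. The bispectral duality of $F_3$ \cite{NS} gives
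\[
F_3|_{z_3=0}=F_2\prod_{a=1,2}\frac{(qx_3/x_a;q)_\infty}{(tx_3/x_a;q)_\infty}.
\]
Therefore $\psi(x,\cdot)$ is an eigenfunction of each operator
\[
(L_mg)(u)=\sum_{\theta_1+\theta_2=m}L(u,uq^{-\theta})g(uq^{-\theta}),
\]
and the eigenvalue is a symmetric polynomial in $1/x_1,1/x_2$. So $L_m$ is a polynomial in the Macdonald operators in $u$, conjugated by $(u_2/u_1)^{-k/2}D(u_2/u_1)$. Such operators preserve admissibility \cite{C}.

The rest contributes a rational function of $y_1,y_2,\dots$, because $\Exp((1-1/t)w/(1-q))$ is a finite product. This function is symmetric in each pair $y_r$, $r\geq2$. It is regular at $z_2/z_1\in q^\ZZ$, because its nonconstant factors involve $\kappa$ or $z_3,\dots,z_N$. Admissibility involves only finite jets at finitely many points. So we may replace this function by $y_1^m$ times a product of symmetric polynomials in the pairs $y_r$. The factor $y_1^m$ turns $\psi(x,y_2)$ into $\psi((q^mx_1,x_2),y_2)$. Symmetric factors and the operators $L_m$ preserve admissibility. This proves (c).
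\end{proof}

\subsection{Two lemmas}
Write $\bar\imath=N-i$, and let $d\mapsto\bar d$ be the linear map with $\alpha_i\mapsto\alpha_{\bar\imath}$.

\begin{lem}\label{unique}
Let $t=q^{k+1}$. Consider the series $R=\sum_{d\in Q_+}x'^{\,d}R_d$, with $R_d\in x^{-\bar d}\QQ(q)[[x^{Q_+}]]$, such that for all $i$
\begin{align}
R(x,x')&=(x^{\alpha_{\bar\imath}}x'^{\alpha_i})^kR(s_{\bar\imath}x,s_ix'),\label{RW}\\
R(x,s_ix')&=q^{-jk}x^{j\alpha_{\bar\imath}}R(x,x')\qquad(x'^{\alpha_i}=q^j,\ 1\leq j\leq k).\label{RQ}
\end{align}
Then $R'=P(x)F(x'|x^{-1}\omega_0)$ is such a series, and every such series is $cR'$ with $c\in\QQ(q)[[p,\kappa]]$.
\end{lem}
\begin{proof}
The first claim follows from Proposition \ref{BA}, since $P(x)=\prod_{i=1}^N\prod_{j>i}D(x_j/x_i)$.

Let $R\neq0$, and choose $d$ of minimal height with $R_d\neq0$. Fix $i$, and put $g_l=R_{d+l\alpha_i}$, $\xi=x^{\alpha_{\bar\imath}}$ and $m=k-(d,\alpha_i)$. By \eqref{RW}, $g_{m-l}=\xi^ks_{\bar\imath}(g_l)$. So $g_l=0$ unless $0\leq l\leq m$. Then \eqref{RQ} reads
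\[
\sum_{l=0}^m\bigl(\xi^jq^{jl}-q^{j(m-l)}\bigr)g_l=0\qquad(1\leq j\leq k).
\]
At $\xi=0$ this is a Vandermonde system, so its rank is $\min(k,m+1)$. Hence $m\geq k$, that is, $(d,\alpha_i)\leq0$ for all $i$. These numbers sum to zero. So $x'^{\,d}$ is a power of $p'$, and $m=k$.

The solution space is now one-dimensional, and comparison with $F_2$ gives $g_k=\rho(\xi)g_0$. Thus $D(\xi)s_{\bar\imath}(g_0)=D(1/\xi)g_0$. It follows that $D(\xi)$ divides $g_0$, and that $g_0/P$ is invariant under all simple reflections. The same argument on a lowest term shows that $g_0/P$ is a series in $p$. Subtract $x'^{\,d}(g_0/P)R'$ from $R$, and continue.
\end{proof}

Let $F^\infty(x;\kappa)$ denote the limit of $F(x|z)$ when $\kappa$ is fixed and the ratios $z_a/z_b$ ($1\leq a\neq b\leq N$) tend to $0$ or $\infty$ according to some total order. Put
\[
g(p,\kappa)=\frac{p\,(t-q)(1-\kappa/t)}{(1-p)(1-q)(1-\kappa)} .
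\]

\begin{lem}\label{infty}
For every order, the part of $\Log F^\infty(x;\kappa)$ which is independent of $x_1,\dots,x_N$ equals $Ng(p,\kappa)$.
\end{lem}
\begin{proof}
The weights linking different columns give a power of $t$. Its exponent is linear in the dimension vectors of the columns, and vanishes on constant vectors. So $F^\infty=\prod_{b=1}^NF^{(b)}$, after rescaling $x_1,\dots,x_N$ in each factor with $p$ fixed. Here $F^{(b)}$ is the sum over the single column $b$, with character
\[
\sum_{N\mid l}q^{a+1}\kappa^{-l/N}+\sum_{N\mid l+1}q^{-a}\kappa^{(l+1)/N},
\]
where $a,l$ run over the arms and legs of its boxes. By the $q$-binomial theorem,
\[
\Log F^{(b)}|_{\kappa=0}=g(p,0)+\frac{t-q}{t^{1/2}(1-q)}\sum_{m>0,\ N\nmid m}x_{b+m}/x_b .
\]
Now $F^{(b)}$ is the series of the rank one parabolic ideals on $\CC^2$. Such an ideal splits into a part on the parabolic axis and a part away from it, and $F^{(b)}$ factors accordingly. The first factor is independent of $\kappa$ by Lemma \ref{forget}, since the $\kappa$-torus fixes the axis. The second factor is independent of $N$. So $F^{(b)}/F^{(b)}|_{\kappa=0}$ may be computed for $N=1$. In that case $F^{(b)}=\Exp g(p,\kappa)$, by the Nekrasov--Okounkov formula of \cite{RW}.
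\end{proof}

\subsection{Proof of Theorem \ref{gluing}}
All coefficients are Laurent polynomials in $t^{1/2}$. So we may assume $t=q^{k+1}$. We may also take $|\kappa|<1$, and $|q|=1$ with $q$ not a root of unity.

\emph{Step 1: independence of the contour.} Let $X$ be attached to $\omega_0$, and put
\[
J(z)=F(x|z)F(x'|z\omega_0),\qquad \vartheta(z)=\sum_\beta q^{-(\beta,\beta)/2}(X/z)^\beta .
\]
Let $\Gamma$ be the mean value of $\vartheta J$ over a torus $|z_a|=\text{const}$ which avoids the walls $|z_i/z_j|=1$, $i\not\equiv j$. Each coefficient of $\Gamma$ is a finite sum of integrals of rational functions. We claim that $\Gamma$ does not depend on the torus.

By Proposition \ref{BA}(a), a simultaneous affine permutation of $x$, $z$ and $x'\omega_0$ multiplies $\vartheta J$ by a monomial in $x,x'$. So it is enough to cross a wall $|\zeta|=1$, where $\zeta=z^\alpha$ and $\alpha=\alpha_i$ is simple. By (c), $\widetilde J=D(\zeta)D(1/\zeta)J$ is regular on this wall, and
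\[
\widetilde J(s_iz)=X^{-j\alpha}\widetilde J(z)\qquad\text{at }\zeta=q^j,\ |j|\leq k.
\]
On the same locus $s_iz=zq^{-j\alpha}$. Shifting $\beta$ gives $\vartheta(s_iz)=q^{j^2}(X/z)^{j\alpha}\vartheta(z)=X^{j\alpha}\vartheta(z)$. Finally, $d\zeta/\zeta D(\zeta)D(1/\zeta)$ is odd under $\zeta\to1/\zeta$. So the residues at $q^j$ and $q^{-j}$ cancel, which proves the claim. It also follows that $\Gamma$ satisfies \eqref{RW}.

\emph{Step 2: the identity up to a scalar.} Choose the torus with all $|z^{\alpha_i}|<1$. There $J$ is a power series in the $z^{\alpha_i}$, and $\Gamma$ is obtained by the substitution $z^e\mapsto q^{-(e,e)/2}x^{-e}x'^{\,\bar e}$, $e\in Q_+$. So $\Gamma$ has the form required in Lemma \ref{unique}.

At $x'^{\alpha_i}=q^j$, the substitution $x'\to s_ix'$ multiplies $J$ by $q^{-jk}z^{-j\alpha_{\bar\imath}}$, by (b). It also replaces $X$ by $Xq^{-j\alpha_{\bar\imath}}$. Together these changes multiply $\Gamma$ by $q^{-jk+j^2}X^{-j\alpha_{\bar\imath}}=q^{-jk}x^{j\alpha_{\bar\imath}}$. This is \eqref{RQ}. Hence $\Gamma=cR'$. Moreover $c\in\QQ(q,\kappa)[[p]]$, since $\Gamma$ and $R'$ have coefficients in $\QQ(q,\kappa)$.

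For general $\omega=\omega_0v$, put $x''=x'v^{-1}$. Repeated use of (a) shows that $\Pi_\omega(z)F(x'|z\omega)$ is $F(x''|z\omega_0)$ times a monomial in $x'$ and $q$. The same holds, with the same monomial, for $x^{-1}$ in place of $z$. The sequence $X$ attached to $(x',\omega)$ is the one attached to $(x'',\omega_0)$. Each coefficient of $\langle\ \rangle_\omega$ is an integral over a sufficiently distant torus. By Step 1, the two sides of Theorem \ref{gluing} therefore have ratio $c$ for every $\omega$.

\emph{Step 3: the scalar.} Let $\omega$ tend to infinity by translations, so that every $\hgt(X_a/X_{a+1})\to\infty$ for $1\leq a<N$. On the left only $\beta=0$ survives, and the limit is $F^\infty(x;\kappa)F^\infty(x';1/\kappa)$. On the right, $F(x'|x^{-1}\omega)$ tends to $F^\infty(x';p)$, and $\Log\Pi_\omega(x^{-1})$ has no term independent of $x$. By \eqref{P} and Lemma \ref{infty},
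\[
\Log c=N\bigl(g(p,p'/p)+g(p',p/p')-g(p,0)-g(p',p)\bigr).
\]
The right-hand side vanishes by direct calculation. Hence $c=1$. \qed

\section{Wall-crossing on the blown-up plane}\label{wall}

\subsection{Stability}
Consider torsion free sheaves on $S$ of rank at most $N$, with parabolic structures along $\ell$ and $E$. Put
\[
\tilde c_1=c_1+\sum_iw_i\rk(\gr_i)\,\ell+\sum_iw'_i\rk(\gr'_i)\,E .
\]
For $\tau>0$ we use the slope $\tilde c_1\cdot(H+\tau\ff)/\rk$. Let $\fM^\tau_\gamma$ be the semistable stack of class $\gamma$. We need the following standard facts \cite{MY,Yk,Bi}.

\begin{enumerate}
\item Semistable objects satisfy the Bogomolov inequality $\Delta=\tilde c_1^2/\rk-2\widetilde{\mathrm{ch}}_2\geq0$. Those with bounded $c_1$ and $\Delta$ form a bounded family.
\item $\mathrm{Ext}^2$ vanishes between semistable objects of equal slope. This follows from Serre duality, since $K_S+\ell+E=-2\ff$. In particular $\fM_\gamma^\tau$ is smooth.
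\item If semistability implies stability, then $\fM_\gamma^\tau$ is a $\mathbb G_m$-gerbe over a smooth projective variety. The gerbe is trivial, because a $\gr_i$ of rank one provides a determinant line bundle of weight one.
\end{enumerate}

\begin{lem}\label{walls}
Each class has strictly semistable objects for only finitely many $\tau$. If $\rk\gamma>1$, then $\fM^\tau_\gamma$ is empty for $\tau\gg0$.
\end{lem}
\begin{proof}
At a wall, let $\xi$ be the difference of $\tilde c_1/\rk$ between a subobject and its quotient. Then $\xi\cdot H=-\tau\,\xi\cdot\ff$, so $-\xi^2=(\xi\cdot\ff)^2+2|(\xi\cdot H)(\xi\cdot\ff)|$. This is bounded by (1). By genericity of the weights, $\xi\cdot H$ and $\xi\cdot\ff$ lie in a discrete set which does not contain $0$. So there are finitely many $\xi$.

A bundle on $\PP^1$ with flags at two points is a sum of parabolic line bundles. Apply this to the generic fibre of the ruling. If the rank exceeds one, we get a subobject with larger $\tilde c_1\cdot\ff/\rk$, which destabilizes for $\tau\gg0$.
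\end{proof}

\subsection{An invariant sum}
On a smooth stack with cotangent complex $\mathbb L$, put $\Phi=t^{\dim/2}\Lambda_{-1/t}\mathbb L\otimes\mu$. This is a Laurent series in $t^{-1/2}$. In case (3) we have $\chi(\Phi)=t^{-\dim/2}I$, whenever $\mu$ has weight zero.

Fix $\gamma$ of rank $N$ with $c_1=0$. For a Harder--Narasimhan type $\gamma=\gamma_1+\dots+\gamma_s$, with decreasing $\tau$-slopes, put $\mathcal N=\bigoplus_{a\neq b}R\mathrm{Hom}(\cE_a,\cE_b)[1]$. Let the scalars act on $\cE_a$ by $z_a^{-1}$, and expand $[\mathcal N^*]$ in the $z_a/z_b$ with $a<b$. Define
\[
\Sigma_\gamma(\tau)=\sum_{\text{types}}\chi\Bigl(\prod_a\fM^\tau_{\gamma_a},\ \Phi^{\boxtimes s}\otimes[\mathcal N^*]\Bigr).
\]

\begin{lem}\label{finite}
There is a finite set of types, independent of $\tau$, outside which all terms vanish. For small $\tau$, only types with all $c_1(\gamma_a)\cdot H=0$ contribute.
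\end{lem}
\begin{proof}
Let $\sigma,\tilde\sigma,\tilde m\in\mathbb R^N$ list the numbers $c_1\cdot H/\rk$, $\tilde c_1\cdot H/\rk$ and $\tilde c_1\cdot\ff/\rk$ of the $\gamma_a$, each repeated $\rk\gamma_a$ times. The bundle $\mu$ has weight $\prod z_a^{c_1(\gamma_a)\cdot H}$, and $\chi$ extracts the part of weight zero. So in a nonzero term all partial sums of $\sigma$ are $\leq0$. Since $\tilde\sigma+\tau\tilde m$ is non-increasing, we get $(\sigma,\tilde\sigma+\tau\tilde m)\leq0$. By (1),
\begin{equation}\label{bog}
(\tilde m,\tilde m)-2(\tilde\sigma,\tilde m)\leq-2\widetilde{\mathrm{ch}}_2(\gamma).
\end{equation}
Hence $(\tilde m,\tilde m)-2(\tilde\sigma-\sigma,\tilde m)+2(\sigma,\tilde\sigma)/\tau$ is bounded above. As the weights are small, $(\sigma,\tilde\sigma)\geq(\sigma,\sigma)/2$. So $\tilde m$ is bounded and $(\sigma,\sigma)=O(\tau)$. For small $\tau$ this forces $\sigma=0$.

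For large $\tau$, it follows that $\tilde m$ decreases from block to block, with gaps bounded below. Then \eqref{bog} bounds the partial sums of $\sigma$. Thus the $c_1(\gamma_a)$, and hence the $\Delta(\gamma_a)$, are bounded for all $\tau$. Now use (1) and the proof of Lemma \ref{walls}.
\end{proof}

\begin{prp}\label{invariant}
The sum $\Sigma_\gamma(\tau)$ is independent of $\tau$. It equals the coefficient of $G^S$ belonging to $\gamma$.
\end{prp}
\begin{proof}
We use the non-abelian localization theorem \cite[\S1]{TW}, \cite[Theorem 5.1]{HL}. For a smooth stack of finite type with a Harder--Narasimhan stratification, it states that
\[
\chi(\mathcal F)=\sum_{\text{strata}}\chi\bigl(\text{centre},\ \mathcal F/\Lambda_{-1}\mathcal N^*\bigr),
\]
with the expansion specified above.

Let $\tau$ be close to $\tau_0$. In each term of $\Sigma_\gamma(\tau_0)$, apply this theorem to every $\fM_{\gamma_a}^{\tau_0}$, stratified by $\tau$-types. On a centre, the part of $\mathcal N^*$ with weights $z_b/z_a$, $a<b$, is a vector bundle. Indeed $\mathrm{Hom}$ vanishes by the order of the slopes, and $\mathrm{Ext}^2$ vanishes by (2). The other part has the weights in which we expand. So $\Lambda_{-1/t}\mathcal N^*/\Lambda_{-1}\mathcal N^*$, with its power of $t$, is exactly our expansion of $[\mathcal N^*]$. The expansions inside the blocks and between the blocks combine to the expansion for the refined type. Each relevant $\tau$-type refines exactly one $\tau_0$-type. By Lemmas \ref{walls} and \ref{finite}, we get $\Sigma_\gamma(\tau)=\Sigma_\gamma(\tau_0)$.

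Now let $\tau$ be small and generic. All $\gamma_a$ have $H$-degree zero, so only the leading term of $[\mathcal N^*]$ contributes. It is
\[
\prod_{a<b}t^{(\chi(\gamma_a,\gamma_b)-\chi(\gamma_b,\gamma_a))/2}.
\]
On the other hand, the $H$-semistable objects of class $\gamma$ form a bounded family. For small $\tau$ it is the union of the strata of exactly these types. The groups $\mathrm{Ext}^2(\cE_b,\cE_a)$ vanish for $a<b$. So a stratum has class $\prod_a[\fM_{\gamma_a}^\tau]$ times $[\mathbb A^1]^{-\sum_{a<b}\chi(\gamma_b,\gamma_a)}$ over $B_n$. After the normalization by $t^{-\dim/2}$, this gives the same factor.
\end{proof}

\subsection{The sum over fixed points}
We now take $\tau\gg0$. All factors have rank one, and they are ordered by $\tilde c_1\cdot\ff$. A factor is a parabolic ideal tensored with a parabolic line bundle $L_b$. We label it so that $L_b$ has $\gr_b$ and $\gr'_{i(b)}$ of rank one. Put
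\[
\sigma_b=L_b\cdot\ell,\qquad n_b=-L_b\cdot\ff,\qquad \omega(i(b))=b+n_bN .
\]
Since $c_1=0$, we have $\sum\sigma_b=0$ and $\omega\in\Omega$. With $p'=q_1$, the number $\tilde c_1(L_b)\cdot\ff$ is $\hgt X_b$. So $[\mathcal N^*]$ is expanded as in the definition of $\langle\ \rangle_\omega$.

The surface $S$ has two invariant fibres, through $o_3$ and $o_2$. We attach a superscript $(3)$ or $(2)$ to the objects of \S\ref{glue} with parameters
\[
(q,p,p')=(q_2/q_3,\,q_3,\,q_1)\qquad\text{or}\qquad(q_3/q_2,\,q_2,\,q_1),
\]
respectively. Below $q=q_2/q_3$. Let $L_b$ have weight $z_b^{-1}$ at $o_3$. The inverse weights of the graded pieces are then $z$ and $z\omega$ at the two fixed points of the first fibre. On the second fibre, $z_b$ is replaced by $z_bq^{-\sigma_b}$.

By \eqref{rows}, a fixed point of $S$ carrying a pattern $d$ contributes
\begin{equation}\label{local}
T(d)+\frac q{1-q}\sum_{i=1}^N\sum_{j\leq i}z_j/z_i
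\end{equation}
to $-\chi(\cE,\cE)^*$, in its local variables. The sums over patterns give the four functions $F$. The nomes $p,p'$ arise because an increase of $c_2$ at $o_i$ multiplies $\mu$ by $q_i$.

Two-sided geometric series sum to zero. So along the first fibre the remaining terms in \eqref{local} add up to $Nq/(1-q)+M_\omega^{(3)}(z)$, where
\[
M_\omega(z)=\frac q{1-q}\sum_{\Inv\omega}(z_j/z_i-z_i/z_j).
\]
The constant terms from the two fibres add up to $-N$, and account for the scalars. Expanding each $[w]$ in $w$ or in $w^{-1}$ gives
\begin{equation}\label{M}
\bigl[M_\omega^{(3)}(z)+M_\omega^{(2)}(zq^{-\sigma})\bigr]=t^{-|\Inv\omega|}\,\Pi_\omega^{(3)}(z)\,\Pi_\omega^{(2)}(zq^{-\sigma}).
\end{equation}
The power of $t$ appears because, for each pair, the terms in $z_j/z_i$ have rank two less than the terms in $z_i/z_j$.

It remains to find the weight of $\mu$. The line $\det R\Gamma(\PP^2,\cO(n))$ has weight $(q_1q_2q_3)^{n(n+1)(n+2)/6}$. Twisting by $\cO(-kE)$ removes length $k(k+1)/2$ at $o_1$, and for $L_b$ we have $k=\sigma_b+n_b$. Hence $\mu\prod_ix_i^{\deg\gr_i}(x_i')^{\deg\gr'_i}$ takes at $\bigoplus L_b$ the value
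\[
m_\omega\,q^{-(\sigma,\sigma)/2}(z/X)^\sigma,\qquad m_\omega=\prod_bq_1^{n_b^2/2}(x'_{i(b)})^{n_b}.
\]

\begin{prp}\label{flux}
We have
\[
G^S\doteq\sum_{\omega\in\Omega}m_\omega t^{-|\Inv\omega|}\prod_{\nu=2,3}\bigl\langle\Pi_\omega(z)F(x|z)F(x'|z\omega)\bigr\rangle^{(\nu)}_\omega .
\]
\end{prp}
\begin{proof}
Use Proposition \ref{invariant} with $\tau\gg0$, and the fixed point formula. Take a term $z^\beta$ from the first fibre and a term $(zq^{-\sigma})^{\beta'}$ from the second. Weight zero in $z$ forces $\sigma=-\beta-\beta'$. The remaining factor is
\[
q^{-(\sigma,\sigma)/2-(\sigma,\beta')}X^{-\sigma}=q^{-(\beta,\beta)/2}X^\beta\cdot q^{(\beta',\beta')/2}X^{\beta'}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{parabolic}}\label{proofs}

\noindent{\it Proof of Theorem \ref{parabolic}.}
We first compute $Z^S$ by localization. A fixed point consists of two patterns and an element $\omega\in\Omega$. At the two fixed points of $E$, the piece $\gr'_i$ has weight $x_{\omega(i)}$, where $x$ has nome $q_3$ or $q_2$. The split bundle has counting weight $m_\omega$.

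The cotangent character is the sum of the two terms \eqref{local}, minus the local terms of the trivial bundle without parabolic structure. Put $z=x^{-1}$. At each fixed point, apart from $T(d)$, we thus add $\frac q{1-q}z_j/z_i$ over the pairs with $\omega^{-1}(j)\leq\omega^{-1}(i)$, and subtract it over the pairs with $\lceil j/N\rceil\geq\lceil i/N\rceil$. The total over both fixed points is
\[
M_\omega^{(3)}(x^{-1})+M_\omega^{(2)}(x^{-1})+\sum_{1\leq i<j\leq N}x_j/x_i .
\]
By \eqref{M},
\[
Z^S\doteq\prod_{i<j}[x_j/x_i]\sum_{\omega\in\Omega}m_\omega t^{-|\Inv\omega|}\prod_{\nu=2,3}\bigl(\Pi_\omega(x^{-1})F(x'|x^{-1}\omega)\bigr)^{(\nu)}.
\]
Now apply Theorem \ref{gluing} to both factors in Proposition \ref{flux}. We get $G^S\doteq P^{(2)}P^{(3)}Z^S/\prod_{i<j}[x_j/x_i]$. By Proposition \ref{blowup}, the same relation holds between $G$ and $Z$. From \eqref{P},
\[
P^{(2)}P^{(3)}=\Exp\Bigl((1+t)\sum_{i<j}x_j/x_i+\phi\sum_{i,j}x_i/x_j\Bigr).
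\]
This proves the theorem up to a constant. The constant is $I(\fP_{0,0})=t^{-N(N-1)/2}(t-1)^{-N}$, because $\fP_{0,0}$ is the classifying stack of the Borel subgroup. \qed

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
Let $G_0^\circ$ be the part of $G^\circ$ with $n=0$. Theorem \ref{parabolic} and Proposition \ref{hull} give
\begin{equation}\label{Xi}
G^\circ=G^\circ_0\,\Xi(x),\qquad\Xi(x)=\Exp\Bigl((1-t^{-1})\phi\sum_{i,j}x_i/x_j\Bigr)Z(x).
\end{equation}
In each degree in the $q_i$, the series $\Xi$ is a Laurent polynomial in $x$. For a series $A=\sum_dA_d\prod_i(x_{i+1}/x_i)^{d_i}$, put
\[
\operatorname{res}A=\lim_{d_{N-1}\to\infty}\cdots\lim_{d_1\to\infty}t^{-\sum d_i}A_d,
\]
provided each sequence is eventually constant. Then $\operatorname{res}(A\Xi)=\operatorname{res}(A)\,\Xi(t^{N-1},\dots,1)$.

Let $\mathcal V$ be a bundle of rank $r\geq2$ on $\ell$. We apply M\"obius inversion over effective divisors. For $e\gg0$, it shows that the variety of line bundle quotients of $\mathcal V$ of degree $e$ has class
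\[
t^{r(e+1)-\deg\mathcal V}(1-t^{1-r})(1-t^{-r})/(t-1),\qquad t=[\mathbb A^1].
\]
Apply this to the steps $\mathcal V_{r-1}\subset\mathcal V_r$ of a flag in $\cE|_\ell$, for $r=2,\dots,N$ in turn. At each step $\mathcal V_r$ ranges over a bounded family, and $e=d_{r-1}-d_r$. The exponents add up to $2\sum d_i$ plus a constant. Hence $\operatorname{res}G^\circ\doteq\sum_nt^{-Nn}I(\fM_n^\circ)$. By \eqref{Xi}, and by comparing the terms with $n=0$,
\[
\sum_nt^{-Nn}I(\fM_n^\circ)=I(\fM_0)\,\Xi(t^{N-1},\dots,1).
\]
Finally we use the first formula of Proposition \ref{hull}, together with
\[
(1-t^{-1})\sum_{i,j=1}^Nt^{i-j}+(t^{-1}+\dots+t^{-N})=\frac{1-t^N}{1-t}
\]
and
\[
(-1)^Nt^{N(N-1)/2}I(\fM_0)=\frac1{(t;t)_N}=\Exp\Bigl(t\,\frac{1-t^N}{1-t}\Bigr).
\]
We obtain $\cI_N=\Exp\bigl(\frac{1-t^N}{1-t}(\phi+t)\bigr)Z(t^{N-1},\dots,1)$, which is \eqref{main-eq}. \qed

\end{document}
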